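# Algebraic Darboux coordinates on contact log varieties and conical symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Darboux's theorem holds in the étale topology at a general point of every projective contact snc pair. It also holds at every smooth point of a conical symplectic variety, of its filtered Poisson deformations and of its projective symplectic resolutions. The coordinates come from residues on a space of curves with prescribed jets.

***Keywords:*** contact structure; symplectic singularity; Darboux theorem; free curve; simple normal crossing divisor

## Introduction

A holomorphic symplectic form is locally $\sum du_i\wedge dy_i$, and a holomorphic contact structure is locally the kernel of $dS+\sum u_i\,dy_i$. These coordinates solve differential equations, so they are often transcendental even when the structure is algebraic. We call a point a *Darboux point* if the coordinates can be chosen regular on an étale neighbourhood of it. For example, the torus with the form $dx\wedge dy/xy$ has no Darboux points.

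A *contact snc pair* consists of a smooth variety $X$ of dimension $2r+1$, a simple normal crossing divisor $D$, and a form $\theta\in H^0(X,\Omega^1_X(\log D)\otimes L)$ with values in a line bundle such that $\theta\wedge(d\theta)^r$ is nowhere zero. A. Langer [La] began the study of projective pairs of this kind. One of his stated aims is to show that they have a well-defined local algebraic structure, despite the failure of Darboux's theorem in algebraic geometry.

For $D=0$ such a structure can be read off from the classification. By [KPSW], [De] and the recent solution of the LeBrun–Salamon conjecture [OAI], [HLW], the variety $X$ is a projectivized tangent bundle or an adjoint variety, and both have explicit Darboux charts. For $D\ne0$, [La, Theorem 0.1] describes $X$ as a projective bundle under an assumption on its log contractions. It leaves open log Fano pairs with $b_2=1$ and pairs whose elementary log contractions are all birational.

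Our aim is to construct algebraic Darboux coordinates without any classification. We call a morphism $f:\mathbb P^1\to X$ a *free curve* if $f^*T_X(-\log D)$ is nef and has positive degree.

**Theorem 0.1.** *Let $(X,D)$ be a projective contact snc pair. Every point of $X\setminus D$ lying on a free curve is a Darboux point, and the set of such points contains a dense open subset of $X$. In particular, $X$ is covered by algebraic Legendrian subvarieties.*

The same method applies to singular contact Fano varieties and to the cones over them, where it reaches every smooth point.

A *conical symplectic variety* is a variety $N=\operatorname{Spec}R$ with symplectic singularities [Be], where $R=\bigoplus_{i\ge0}R_i$, $R_0=\mathbb C$, and the symplectic form has weight $w>0$. A *filtered deformation* of $N$ is the spectrum of a filtered Poisson algebra $\mathcal A=\bigcup F_i$ with $\{F_i,F_j\}\subset F_{i+j-w}$ and $\operatorname{gr}\mathcal A\simeq R$ as graded Poisson algebras. The variety $N$ is a filtered deformation of itself.

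**Theorem 0.2.** *Let $N$ be a conical symplectic variety, and let $M$ be one of the following:*

1. *the smooth locus of a filtered deformation of $N$,*
2. *a projective symplectic resolution of $N$.*

*Then every point of $M$ is a Darboux point. Moreover, if $\mathbb G_m$ acts freely on an invariant open subset $N_0\subset N_{\rm reg}$, then every point of the contact manifold $N_0/\mathbb G_m$ is a Darboux point.*

The theorem covers normalized nilpotent orbit closures, Slodowy varieties, conical quiver varieties and their resolutions, and the Calogero–Moser spaces of [EG]. The last assertion applies to the smooth locus of the contact Fano varieties of [Śm].

**Corollary 0.3.** *Let $M$ be as in Theorem 0.2, of dimension $2n$, and let $x\in M$.*

1. *The henselization of $\mathcal O_{M,x}$ is isomorphic, as a Poisson algebra, to that of the standard symplectic space $\mathbb A^{2n}$ at the origin.*
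2. *The Poisson field $\mathbb C(M)$ and the standard Poisson field $\mathbb C(u_1,\dots,u_n,y_1,\dots,y_n)$ have a common finite extension.*
3. *Every smooth formal Lagrangian germ at $x$ agrees, to any prescribed order, with a smooth branch of an algebraic Lagrangian subvariety.*

Part (2) says that the Poisson analogue of the Gelfand–Kirillov conjecture [GK] holds for all these varieties after a finite extension. The extension cannot be omitted (Example 5.4).

Both theorems follow from one criterion, which needs no completeness of the ambient variety.

**Theorem 0.4.** *Let $(W,\Delta)$ be a quasi-projective snc pair and let $A$ be a divisor supported on $\Delta$. Let $\omega$ be a symplectic form on $W\setminus\Delta$ that extends to an everywhere nondegenerate section of $\Omega^2_W(\log\Delta)(A)$. Let $f:C\to W$ be a morphism from a smooth projective curve and let $x\in f(C)\setminus\Delta$. Assume that one of the following holds:*

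1. *$f^*T_W(-\log\Delta)$ is ample,*
2. *$C=\mathbb P^1$, the bundle $f^*T_W(-\log\Delta)$ is nef of positive degree, and $\omega=d\theta$ for some $\theta\in H^0(W,\Omega^1_W(\log\Delta)(A))$.*

*Then $x$ is a Darboux point. In either case, if $\omega=d\theta$ with $\theta\in H^0(W,\Omega^1_W(\log\Delta)(A))$, then $\theta=dS+\sum u_i\,dy_i$ on an étale neighbourhood of $x$.*

The idea of the proof is that formal Darboux coordinates, truncated at a finite order, are algebraic. We use them to impose linear Lagrangian conditions on the jets of a curve at finitely many auxiliary points. The residue theorem carries these conditions to the point $x$, where the curves satisfying them sweep out an exact Lagrangian subvariety. Varying the conditions gives a Lagrangian fibration.

We prove nothing about points of $D$, about points of $X\setminus D$ that lie on no free curve, or about singular points of $N$.

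### Relation to other work

The formal local structure of symplectic singularities was described by D. Kaledin [Ka]. Theorem 0.4 is similar in spirit to the theorem of F. Bogomolov and M. McQuillan [BM], in which ampleness along a curve forces the leaves of a foliation to be algebraic.

The use of 2-forms on the space of sections of a symplectic fibration goes back to the twistor construction [HKLR]. Lagrangians defined by such sections and Serre duality appear in [GR]. The simplest model for our charts is the tangent map of twistor conics through a point, used in the proofs of the LeBrun–Salamon conjecture (see [Fu]). Legendrian families of lines on nilpotent orbit closures were studied by M. Kwon [Kw]. Y. Odaka [Od] proved that symplectic singularities are hyperkähler cones; our argument is algebraic and does not use this.

Lemma 1.3 is Mori's Frobenius argument [Mo], which was used in a similar way for curves of higher genus in [JLR]. The density statement in Theorem 0.1, and nothing else, relies on the recent preprint [CT].

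Section 1 contains preliminaries. In Section 2 we modify symplectic bundles on curves, and in Section 3 we construct the coordinates. Theorems 0.4 and 0.1 are proved in Section 4. Theorem 0.2 and its corollary are proved in Section 5.

### Notation

We work over $\mathbb C$. For a vector bundle $V$ on a curve of genus $g$, we write $\mu_{\min}(V)$ for the least slope of a nonzero quotient bundle. We use two standard facts: $H^1(V)=0$ if $\mu_{\min}(V)>2g-2$, and $V$ is ample if and only if $\mu_{\min}(V)>0$ [Ha]. An open subset is *big* if its complement has codimension at least $2$.

## 1. Preliminaries

In this section we pass from symplectic to contact coordinates and show how to find positive curves through a given point.

### 1.1. Darboux points

Let $\theta$ be a 1-form such that $d\theta$ is symplectic. A point is a *Darboux point of $\theta$* if $\theta=dS+\sum u_i\,dy_i$ for regular functions on an étale neighbourhood of it, the number of summands being half the dimension. By nondegeneracy, the $u_i$ and $y_i$ are then étale coordinates.

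**Lemma 1.1.** *Let $M\to X$ be a principal $\mathbb G_m$-bundle over a contact manifold. Let $\theta$ be a homogeneous 1-form on $M$ such that $d\theta$ is symplectic and $\ker\theta$ is the preimage of the contact distribution. Then Darboux points of $\theta$ map to Darboux points of $X$.*

*Proof.* Write $\theta=dS+\sum_{i=0}^r u_i\,dy_i$ near $m\in M$. The Euler field has nonzero derivative on one of the coordinates at $m$. Since $u\,dy=d(uy)-y\,du$, we may assume that this coordinate is $y_0$. The level set of $y_0$ through $m$ is then étale over $X$ at $m$, and $\theta$ restricts on it to $dS+\sum_{i=1}^r u_i\,dy_i$. ∎

### 1.2. Positive curves

**Lemma 1.2.** *Let $Y$ be a normal projective variety of dimension $m\ge2$, let $W\subset Y_{\rm reg}$ be a big open subset, and let $\mathcal T$ be a vector bundle on $W$. Let $H$ be a nef Cartier divisor on $Y$ such that $c_1(Q)\cdot H^{m-1}>0$ for every nonzero torsion-free quotient $Q$ of $\mathcal T$. Then every $x\in W$ lies in the image of a morphism $f:C\to W$ from a smooth projective curve with $f^*\mathcal T$ ample.*

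*Proof.* Blow up $x$, pull back $H$ and $\mathcal T$, and choose an ample divisor $H'$ on the blow-up. Every nonzero torsion-free quotient of $\mathcal T$ still has slope at least $1/\operatorname{rk}\mathcal T$ with respect to $H^{m-1}$. The slopes with respect to $H^{m-1-j}H'^j$ are bounded below, since a twist of $\mathcal T$ is globally generated. So all slopes with respect to $(H+\epsilon H')^{m-1}$ are positive for some small rational $\epsilon>0$.

By the restriction theorem [MR], [Fl], the bundle $\mathcal T$ is ample on a general complete intersection curve of high degree for this polarization. This curve is smooth, lies over $W$, and meets the exceptional divisor. ∎

**Lemma 1.3.** *Let $W$ be a smooth quasi-projective variety and let $\mathcal T\subset T_W$ be a locally free subsheaf which equals $T_W$ near $x$. Let $f:C\to W$ be a morphism from a smooth projective curve of genus $g$, with $f(c)=x$ and $f^*\mathcal T$ ample. Then for every $b$ there is a morphism $f':C'\to W$ from a smooth projective curve of genus $g$, passing through $x$, with $\mu_{\min}(f'^*\mathcal T)>b$.*

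*Proof.* The data are defined over a finitely generated subring $B\subset\mathbb C$ that is smooth over $\mathbb Z$. After localizing $B$, reduce at a closed point and pass to an algebraic closure $k$ of its residue field, of characteristic $p$. We may assume that the hypotheses still hold over $k$.

Let $f_e:C_e\to W_k$ be the composition of the reduction of $f$ with the $e$-th $k$-linear Frobenius morphism, and let $c_e$ be the point over $c$. By ampleness, there is $\epsilon>0$ with $\mu_{\min}(f_e^*\mathcal T)\ge\epsilon p^e$ for all $e$. Fix $e$ with $\epsilon p^e>\max(b,2g-1)$. Then $H^1(f_e^*\mathcal T(-c_e))=0$. The sheaf $f_e^*T_W/f_e^*\mathcal T$ is torsion, so $H^1(f_e^*T_W(-c_e))=0$ as well.

Let $O$ be the ring of Witt vectors of $k$. The map $B\to k$ lifts to an injection $B\to O$: send étale coordinates to algebraically independent lifts. Lift the pointed curve $(C_e,c_e)$ to $O$. The scheme of morphisms to $W_O$ sending the marked point to $x$ is smooth over $O$ at $f_e$, so $f_e$ lifts.

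By semicontinuity, $\mu_{\min}>b$ on the geometric generic fibre. Finally, an algebraic closure of $\operatorname{Frac}O$ is isomorphic to $\mathbb C$ over $\operatorname{Frac}B$. ∎

## 2. Symplectic bundles on curves

In this section we find the linear conditions that will be imposed on jets. Let $C$ be a smooth projective curve of genus $g$, with canonical bundle $K$, and let $c\in C$.

**Lemma 2.1.** *Let $V$ be a vector bundle of rank $2n$ on $C$ with a perfect alternating pairing into a line bundle $\mathcal L$. Assume that $\mu_{\min}(V)\ge4g$ and $\deg\mathcal L>8g$. Then there exist an effective divisor $Z$ not containing $c$, with $\deg Z_{\rm red}=2g+1$, and a subsheaf $V'\subset V(-Z_{\rm red})$, equal to $V$ outside $Z$, such that:*

1. *$\mathcal L(-Z)\simeq K(c)$,*
2. *the pairing on $V'$ takes values in $\mathcal L(-Z)$ and is perfect,*
3. *$H^1(V')=0$, $h^0(V')=n$, and $H^0(V')\to V_c$ is injective.*

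*Proof.* Set $d=\deg\mathcal L$ and choose a point $z\ne c$. The line bundle $\mathcal L\otimes K^{-1}(-c-(d-8g+1)z)$ has degree $6g$, so it has a cube root of degree $2g$. This root is globally generated, so it has a reduced member $G$ avoiding $c$ and $z$. For $g=0$ we have $G=0$. Put
$$Z=(d-8g+1)z+3G,\qquad B_0=Z-2Z_{\rm red}=(d-8g-1)z+G .$$
Then (1) holds.

Consider pairs $(E,B)$, where $0\le B\le B_0$ and $E\subset V(-Z_{\rm red})$ is a subsheaf, equal to $V$ outside $Z$, on which the pairing is perfect with values in $K(c+B)$. Serre duality gives
$$H^1(E)^*=H^0(E(-c-B)).\tag{2.1}$$
We start with $(V(-Z_{\rm red}),B_0)$. Here $H^1=0$, because $\mu_{\min}\ge2g-1$. We remove the points of $B$ one at a time, first the copies of $z$ and then the points of $G$, keeping $H^1(E)=0$.

Let $b$ be the point to be removed. By our choice of order, either $\deg B\ge2g$ or $b$ has multiplicity one in $B$. For a Lagrangian subspace $\ell\subset E_b$, set $E_\ell=\ker(E\to E_b/\ell)$. The pairing on $E_\ell$ is perfect with values in $K(c+B-b)$.

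Let $U=H^0(E(-c-B+b))$. By (2.1), evaluation at $b$ embeds $U$ in $E_b$, after trivializing the twist at $b$. Applying (2.1) to $(E_\ell,B-b)$ shows that $H^1(E_\ell)=0$ if and only if $U\cap\ell=0$.

We claim that $U$ is isotropic. Two elements of $U$ pair to a section of $K(-c-B+2b)$, and we must show that this section vanishes at $b$. If $\deg B\ge2g$, this line bundle has negative degree. If $b$ has multiplicity one in $B$, the section is a 1-form whose only possible pole is a simple pole at $b$, and its residue is zero. This proves the claim.

An isotropic subspace meets some Lagrangian subspace trivially, so a suitable $\ell$ exists. When $B=0$ we obtain $V'$. It has degree $n(2g-1)$, so $h^0(V')=n$. Finally, (2.1) gives $H^0(V'(-c))=0$. ∎

## 3. Sections of symplectic fibrations

This section contains the main construction. Let $\pi:\mathcal M\to C$ be a smooth morphism of relative dimension $2n$ from a quasi-projective variety to a smooth projective curve of genus $g$. Let $\mathcal L$ be a line bundle on $C$, and let
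$$\Omega\in H^0(\mathcal M,\Omega^2_{\mathcal M/C}\otimes\pi^*\mathcal L)$$
be relatively closed and nondegenerate. A *global primitive* is a section $\Theta$ of $\Omega^1_{\mathcal M/C}\otimes\pi^*\mathcal L$ whose relative differential is $\Omega$.

A trivialization of $\mathcal L_c$ turns these into forms $\Omega_c$ and $\Theta_c$ on the fibre $\mathcal M_c$. Their Darboux points do not depend on the trivialization.

**Proposition 3.1.** *Let $\sigma$ be a section of $\pi$ and let $V=\sigma^*T_{\mathcal M/C}$. Assume that one of the following holds:*

*(a) $\mu_{\min}(V)>4g$,*

*(b) $g=0$, $V$ is nef, $\deg\mathcal L>0$, and a global primitive is given.*

*Then for every $c\in C$ the point $\sigma(c)$ is a Darboux point of $\Omega_c$. If a global primitive $\Theta$ is given, it is a Darboux point of $\Theta_c$.*

*Proof.* The slope of $V$ is $\frac12\deg\mathcal L$, so Lemma 2.1 applies in both cases. Let $Z$ and $V'$ be as in that lemma. Choose a nowhere vanishing section $s$ of $K(c+Z)\otimes\mathcal L^{-1}$, and trivialize $\mathcal L_c$ by $v\mapsto\operatorname{Res}_c(sv)$. The residue theorem gives
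$$v(c)=-\sum_{z\in Z_{\rm red}}\operatorname{Res}_z(sv)\qquad\text{for all } v\in H^0(C,\mathcal L).\tag{3.1}$$

*Step 1. A 1-form on the space of sections.* Let $\operatorname{Sec}$ be the scheme of sections of $\pi$. Its tangent space at $\tau$ is $H^0(\tau^*T_{\mathcal M/C})$, and it is smooth at $\sigma$ because $H^1(V)=0$. Let $\operatorname{ev}:\operatorname{Sec}\to\mathcal M_c$ be evaluation at $c$.

In case (b) put $\mathcal S=\operatorname{Sec}$. In case (a) let $\mathcal S\subset\operatorname{Sec}$ be the subscheme of sections that agree with $\sigma$ on $Z_{\rm red}$. We have $H^1(V(-c))=0$ in case (b) and $H^1(V(-Z_{\rm red}-c))=0$ in case (a). So in both cases $\mathcal S$ is smooth at $\sigma$ and $T_\sigma\mathcal S\to V_c$ is surjective. From now on we work near $\sigma$.

For $z\in Z_{\rm red}$, put $\Theta_z=\Theta$ if a global primitive is given. Otherwise we are in case (a), and we let $\Theta_z$ be a relative primitive of $\Omega$ on the completion of $\mathcal M$ at $\sigma(z)$. Define a 1-form on $\mathcal S$ by
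$$\vartheta(\delta)=-\sum_z\operatorname{Res}_z\bigl(s\,\Theta_z(\delta)\bigr).$$
It is regular, since it depends algebraically on finitely many jets at the points $z$.

The exterior derivative on $\mathcal S$ commutes with taking Taylor coefficients along $C$. Hence (3.1), applied to $v=\Omega(\delta,\delta')$, gives
$$d\vartheta=\operatorname{ev}^*\Omega_c.\tag{3.2}$$
If $\Theta$ is global, then (3.1) applied to $v=\Theta(\delta)$ gives $\vartheta=\operatorname{ev}^*\Theta_c$.

*Step 2. Coordinates at the auxiliary points.* By Lemma 2.1(3), there is a smooth affine $n$-dimensional locally closed subvariety $Y\subset\mathcal S$ through $\sigma$ such that
$$T_\sigma Y\oplus H^0(V')\longrightarrow V_c\tag{3.3}$$
is bijective. Write $\sigma_y$ for the section corresponding to $y\in Y$, and put $B=\mathcal O(Y)$.

Fix $z\in Z_{\rm red}$ and let $m$ be its multiplicity in $Z$. Choose a local parameter $t$ and a trivialization of $\mathcal L$ at $z$. Complete $Y\times\mathcal M$ along the tautological section over $\operatorname{Spf}B[[t]]$. The formal Darboux theorem holds over any $\mathbb Q$-algebra over which there is a symplectic frame. So, after shrinking $Y$, this completion is $\operatorname{Spf}B[[t]][[x_1,\dots,x_{2n}]]$, the section is $x=0$, and
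$$\Omega=\omega_0:=\sum_{i=1}^n dx_i\wedge dx_{n+i}.$$
By the formal Poincaré lemma, there is $F_z\in B[[t]][[x]]$ with
$$\Theta_z=\tfrac12\,\omega_0(x,dx)+d_xF_z.\tag{3.4}$$

At $y=\sigma$, the frame $\partial/\partial x_i$ identifies the completed stalk $\widehat V_z$ with $\mathbb C[[t]]^{2n}$. Let $\Lambda_z$ be the submodule corresponding to $\widehat{V'}_z$. By Lemma 2.1,
$$t^m\mathbb C[[t]]^{2n}\subset\Lambda_z\subset t\,\mathbb C[[t]]^{2n},\qquad \omega_0(\Lambda_z,\Lambda_z)\subset t^m\mathbb C[[t]].\tag{3.5}$$
The first inclusion holds because $\Lambda_z$ is self-dual for $t^{-m}\omega_0$.

*Step 3. The étale neighbourhood.* If $y\in Y$ and $\tau$ is a section with $\tau(z)=\sigma_y(z)$, then $\tau$ has coordinates $x_z(y,\tau)\in t\,\mathbb C[[t]]^{2n}$. Define
$$\mathcal H=\{(y,\tau)\in Y\times\operatorname{Sec}:\ \tau(z)=\sigma_y(z)\text{ and }x_z(y,\tau)\in\Lambda_z\text{ for all }z\in Z_{\rm red}\}.$$

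These conditions are algebraic. Indeed, let $J_z$ be the smooth variety of sections of $\pi$ over $\operatorname{Spec}\mathbb C[t]/(t^m)$. The coordinates $x$ identify the pairs in $Y\times J_z$ that agree at $z$ with $Y\times(t\,\mathbb C[t]/(t^m))^{2n}$. By (3.5), the condition at $z$ says that the jet lies in the smooth subvariety $Y\times(\Lambda_z/t^m\mathbb C[[t]]^{2n})$. We give $\mathcal H$ the scheme structure of the preimage of these subvarieties.

The map $H^0(V)\to\bigoplus_z\widehat V_z/\Lambda_z$ has kernel $H^0(V')$, and it is surjective because $H^1(V')=0$. Therefore $\mathcal H\to Y$ is smooth at $(\sigma,\sigma)$, with relative tangent space $H^0(V')$. It has the section $y\mapsto(y,\sigma_y)$. So (3.3) shows that
$$\mathcal H\longrightarrow\mathcal M_c,\qquad (y,\tau)\longmapsto\tau(c),$$
is étale at $(\sigma,\sigma)$. The second projection maps $\mathcal H$ to $\mathcal S$, and we use it to pull back $\vartheta$.

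*Step 4. The form $\vartheta$ is exact on the fibres of $\mathcal H\to Y$.* Put
$$S(y,\tau)=-\sum_z\operatorname{Res}_z\bigl(s\,F_z(y,t,x_z(y,\tau))\bigr).$$
Since $x_z$ is divisible by $t$, only finitely many terms of $F_z$ contribute. So $S$ is a regular function on $\mathcal H$.

Let $\delta$ be a vector tangent to a fibre of $\mathcal H\to Y$, and let $\dot x_z$ be the corresponding variation of $x_z$. Both $x_z$ and $\dot x_z$ lie in $\Lambda_z$. The form $s$ has a pole of order $m$ at $z$, so $s\,\omega_0(x_z,\dot x_z)$ is regular at $z$ by (3.5). Now (3.4) gives $\vartheta(\delta)=dS(\delta)$.

Thus $\vartheta-dS$ is a section of the pull-back of $\Omega^1_Y$. If $y_1,\dots,y_n$ are étale coordinates on $Y$ at $\sigma$, then near $(\sigma,\sigma)$ we have
$$\vartheta=dS+\sum_{i=1}^n u_i\,dy_i$$
with regular functions $u_i$. Both assertions now follow from Steps 1 and 3. ∎

## 4. Contact snc pairs

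In this section we attach a symplectic fibration to a curve on an snc pair and deduce Theorems 0.4 and 0.1.

### 4.1. Proof of Theorem 0.4

Let $c\in C$ map to $x$, and put $V=f^*T_W(-\log\Delta)$ and $\mathcal L=f^*\mathcal O_W(A)$. In case (1), Lemma 1.3 allows us to assume that $\mu_{\min}(V)>4g$. In case (2), we have $\deg\mathcal L>0$, because $\deg V=\frac12\dim W\cdot\deg\mathcal L$.

Write $\Delta=\sum\Delta_i$ and $A=\sum a_i\Delta_i$, and let $s_i$ be the canonical section of $\mathcal O_W(\Delta_i)$. Let $\mathcal M$ parametrize points $(c',q)\in C\times W$ together with isomorphisms
$$\lambda_i:\mathcal O_W(\Delta_i)_q\to\mathcal O_W(\Delta_i)_{f(c')}\quad\text{such that}\quad\lambda_i(s_i(q))=s_i(f(c')).$$

Locally the equations are $\lambda_ix_i=\varphi_i$, where $x_i$ is an equation of $\Delta_i$ and $\varphi_i$ is a function on $C$. The map $(q,\lambda)\mapsto(\lambda_ix_i(q))_i$ is smooth because $\Delta$ has simple normal crossings. Hence $\mathcal M\to C$ is smooth. The formula
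$$\xi\longmapsto\xi-\sum_i\frac{\xi(x_i)}{x_i}\,\lambda_i\frac{\partial}{\partial\lambda_i}\tag{4.1}$$
identifies the pull-back of $T_W(-\log\Delta)$ with $T_{\mathcal M/C}$.

Composing $\omega$ with $\bigotimes\lambda_i^{a_i}$ gives a nondegenerate relative 2-form $\Omega$ with values in $\mathcal L$. In the same way, $\theta$ gives a relative 1-form $\Theta$. If $f(c')\notin\Delta$, then $\mathcal M_{c'}=W\setminus\Delta$, and the two forms restrict to the same nonzero multiple of $\omega$ and $\theta$. By density, $\Omega$ is relatively closed and $\Theta$ is a global primitive.

Setting $q=f(c')$ and $\lambda_i=\mathrm{id}$ defines a section $\sigma$ with $\sigma(c)=x$ and $\sigma^*T_{\mathcal M/C}=V$. Proposition 3.1 finishes the proof. ∎

### 4.2. Proof of Theorem 0.1

Let $p:W\to X$ be the total space of $L$, with zero section $X_0$ and tautological section $\tau$ of $p^*L$. Put
$$\Delta=X_0+p^*D,\qquad A=X_0,\qquad \theta_W=p^*\theta/\tau\in H^0(W,\Omega^1_W(\log\Delta)(A)).$$
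In a local trivialization, $\theta_W=\alpha/\tau$ and $\tau\,d\theta_W=d\alpha-\frac{d\tau}{\tau}\wedge\alpha$. The $(r+1)$-st power of this form is $-(r+1)\frac{d\tau}{\tau}\wedge\alpha\wedge(d\alpha)^r$. So $d\theta_W$ is a nondegenerate section of $\Omega^2_W(\log\Delta)(A)$.

Let $f$ be a free curve with $f(c)=x\notin D$. Since $\det T_X(-\log D)\simeq L^{r+1}$, the bundle $f^*L$ has positive degree. A section of $f^*L$ that is nonzero at $c$ lifts $f$ to $\tilde f:\mathbb P^1\to W$ with $\tilde f(c)\notin\Delta$.

The bundle $\tilde f^*T_W(-\log\Delta)$ is an extension of $f^*T_X(-\log D)$ by $\mathcal O$, so it is nef of positive degree. By Theorem 0.4(2) and Lemma 1.1, $x$ is a Darboux point.

It remains to find free curves. By Touzet's theorem [To], the divisor $K_X+D$ is not pseudoeffective (see [La, Section 4.3]). We use the following consequence of [BDPP] and of the log bend-and-break conjecture [KM, Conjecture 1.11], which was proved by J.-C. Chen and H.-H. Tseng [CT, Theorem 1.1]:

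> If $(X,D)$ is a projective snc pair and $K_X+D$ is not pseudoeffective, then a general point of $X$ lies in the image of a nonconstant morphism $f:\mathbb P^1\to X$ with $f^{-1}(D)\subset\{\infty\}$.

There are only countably many families of such morphisms with fixed divisors $f^*D_i$. So evaluation at $0$ is dominant on one of them. Its tangent space at $f$ lies in $H^0(f^*T_X(-\log D))$ by [KM, Proposition 5.3]. By generic smoothness, $f^*T_X(-\log D)$ is generated by global sections at $0$ for general $f$, and hence it is nef.

This bundle receives a nonzero map from $T_{\mathbb P^1}(-\infty)=\mathcal O(1)$, so its degree is positive. Thus free curves cover a dense open subset of $X$. In a Darboux chart, the level sets of $(S,y_1,\dots,y_r)$ are Legendrian, which gives the last assertion. ∎

## 5. Conical symplectic varieties

In this section we check the ampleness condition of Theorem 0.4 on natural compactifications of $M$.

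Let $\dim N=2n$ and $X=\operatorname{Proj}R$. After dividing the degrees by their greatest common divisor and reindexing the filtration, we may assume that $\mathbb G_m$ acts effectively. If $E$ is the Euler field, then $\theta=\iota_E\omega/w$ is a primitive of $\omega$ of weight $w$.

### 5.1. Positivity on the cone

**Lemma 5.1.** *Let $X$ be a klt Fano variety. Every nonzero torsion-free quotient $Q$ of $T_X$ has positive degree with respect to every polarization.*

*Proof.* Let $X_1\to X$ be a small $\mathbb Q$-factorialization. W. Ou [Ou, Theorems 1.3 and 1.4] proved that on a $\mathbb Q$-factorial log canonical projective variety with nef anticanonical class, every torsion-free quotient of the tangent sheaf has nonnegative degree on every movable curve class. So $c_1(Q)$ is pseudoeffective on $X_1$. Since $X_1$ is a Mori dream space [BCHM, Corollary 1.3.2], $c_1(Q)$ is $\mathbb Q$-linearly equivalent to an effective divisor.

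If the degree of $Q$ is not positive, this divisor is zero, so $\det Q$ is a torsion class on $X$. The associated cyclic cover is étale in codimension one. It is therefore a klt Fano variety, and hence rationally connected [Zh]. It carries a nonzero reflexive form of degree $\operatorname{rk}Q$, which contradicts [GKKP, Theorem 5.1]. ∎

**Lemma 5.2.** *Let $\Gamma\subset X$ be a general complete intersection curve of high degree, with $\Gamma=X$ if $n=1$. There exist a finite morphism $C\to\Gamma$ from a smooth curve, a principal $\mathbb G_m$-bundle $P\to C$, and an equivariant lift $\phi:P\to N_{\rm reg}\setminus\{0\}$, such that the bundle $V$ on $C$ obtained by descending $\phi^*T_N$ is ample.*

*Proof.* The Euler field will give an exact sequence $0\to\mathcal O_C\to V\to T\to0$. We first choose $\phi$ so that $T$ is ample.

Let $n\ge2$. At a fixed point of $\zeta\ne1$ in $N_{\rm reg}$, the eigenvalues of $\zeta$ come in pairs with product $\zeta^w$. So the fixed locus is symplectic or isotropic, and it has codimension at least $2$. Hence $N\setminus\{0\}\to X$ is a principal bundle over a big open subset of $X_{\rm reg}$. Since $N$ is klt, $X$ is a klt Fano variety [Ko, Proposition 42]. Take $C=\Gamma$ and let $P$ be its preimage. Then $T=T_X|_\Gamma$ is ample by Lemma 5.1 and the restriction theorem.

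Let $n=1$. Adjoin roots of degree one of homogeneous generators of $R$, and normalize a dominating component. Removing the vertex gives a principal bundle $P$ over a smooth curve. The form $\theta$ identifies $T$ with the line bundle of functions of weight $w$ on $P$, which is ample.

In both cases $P$ has nonzero degree, so its Atiyah sequence does not split. The map $d\phi$ preserves Euler fields, so the sequence for $V$ does not split either.

Let $Q$ be a nonzero quotient bundle of $V$. The saturated image of $\mathcal O_C$ in $Q$ has nonnegative degree, and the quotient of $Q$ by it is a quotient of $T$. So $\deg Q>0$ unless $\mathcal O_C\to Q$ is an isomorphism, and that would split the sequence. ∎

### 5.2. Proof of Theorem 0.2

*Step 1. Compactification.* Let $\mathcal R=\bigoplus F_it^i$ be the Rees algebra of $\mathcal A$, and let $\mathcal N=\operatorname{Spec}\mathcal R$. The morphism $t:\mathcal N\to\mathbb A^1$ is flat, with fibre $N$ over $0$ and $\operatorname{Spec}\mathcal A$ over $1$. Since $R$ is normal, so are $\mathcal R$ and $\mathcal A$. Let $\mathcal N^\circ$ be the smooth locus of $t$. It is a big open subset containing $N_{\rm reg}$.

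The relative Poisson bivector is nondegenerate on $\mathcal N^\circ$. Otherwise the closure of its degeneracy divisor would be a cone, and would meet $N$ in dimension at least $2n-1$. It would then meet $N_{\rm reg}$, which is impossible.

Put $\overline M=\operatorname{Proj}\mathcal R$, and let $H=\{t=0\}\simeq X$, an ample $\mathbb Q$-Cartier divisor. The action on $\mathcal N$ is free where $t\ne0$ and at a general point of $N$. So the quotient $W$ of the free locus in $\mathcal N^\circ$ is a big open subset of $\overline M$. The divisor $\Delta=W\cap H$ is smooth, and $W\setminus\Delta$ is the smooth locus of $\operatorname{Spec}\mathcal A$.

As in (4.1), the bundle $T_{\mathcal N^\circ/\mathbb A^1}$ descends to $\mathcal T=T_W(-\log\Delta)$. The relative symplectic form has weight $w$, so it descends to a nondegenerate section of $\Omega^2_W(\log\Delta)(w\Delta)$. If $\mathcal A=R$, then $\mathcal N=N\times\mathbb A^1$, and $\theta$ descends to a section of $\Omega^1_W(\log\Delta)(w\Delta)$.

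*Step 2. Positivity.* Let $Q$ be a torsion-free quotient of $\mathcal T$ of rank $k>0$. The pull-back of $\det Q$ extends to an equivariant line bundle $\mathcal D$ on $\mathcal N^\circ\setminus\{0\}$. The induced map $\bigwedge^kT_{\mathcal N^\circ/\mathbb A^1}\to\mathcal D$ is surjective in codimension one, so it does not vanish identically on $N$.

Pull it back by the map $\phi$ of Lemma 5.2. We obtain a nonzero map from the ample bundle $\bigwedge^kV$ to a line bundle on $C$, which therefore has positive degree. The curve $\Gamma$ is cut out in $\overline M$ by $H$ and by $2n-2$ multiples of $H$. So this degree is a positive multiple of $c_1(Q)\cdot H^{2n-1}$, and $c_1(Q)\cdot H^{2n-1}>0$.

By Lemma 1.2, every point of $W$ lies on a curve on which $\mathcal T$ is ample. Theorem 0.4(1) now proves case (1). For $\mathcal A=R$ it shows that every point of $N_{\rm reg}$ is a Darboux point of $\theta$, so the assertion about $N_0/\mathbb G_m$ follows from Lemma 1.1.

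*Step 3. Resolutions.* Let $\rho:M\to N$ be a projective symplectic resolution. It is the $\operatorname{Proj}$ of the section algebra of a Weil divisor on $N$, whose class is fixed by $\mathbb G_m$. So the action lifts to $M$, and some relatively ample line bundle is linearized. The geometric quotient
$$\overline M'=\bigl((M\times\mathbb A^1)\setminus(\rho^{-1}(0)\times\{0\})\bigr)/\mathbb G_m$$
is then a normal projective variety with a birational morphism to $\overline M=\operatorname{Proj}R[t]$.

Let $W'\subset\overline M'$ be the quotient of the free locus, and let $\Delta'=\{t=0\}\subset W'$. As in Step 1, $W'$ is big, $W'\setminus\Delta'=M$, and $\omega$ extends to a nondegenerate section of $\Omega^2_{W'}(\log\Delta')(w\Delta')$.

The bundle $T_{W'}(-\log\Delta')$ agrees with $\mathcal T$ over a big open subset of $\overline M$, and exceptional divisors have degree zero against the pull-back of $H^{2n-1}$. So Step 2 shows that Lemma 1.2 applies to $W'$ and a multiple of the pull-back of $H$. Theorem 0.4(1) proves case (2). ∎

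### 5.3. Consequences and examples

*Proof of Corollary 0.3.* A Darboux chart is an étale symplectic map from an étale neighbourhood of $x$ to $\mathbb A^{2n}$. This gives (1) and (2).

For (3), after a linear symplectic change of coordinates the germ has the form $u=\partial G/\partial y$ for a power series $G(y)$. Replace $G$ by a Taylor polynomial of high degree, and take the closure in $M$ of the image of the resulting Lagrangian. ∎

**Example 5.3.** Positive degree cannot be dropped from Theorem 0.4. The form $dx\wedge dy/xy$ is nondegenerate as a logarithmic form on a toric compactification, and the logarithmic tangent bundle is trivial, hence nef.

If this form were exact on some étale open set, taking traces would make it exact on a Zariski open set. This is impossible, because its iterated residue at the origin is nonzero.

**Example 5.4.** Let $U$ be a faithful representation of a finite group $G$ such that $U/G$ is not stably rational [Sa]. The conical symplectic variety $(U\oplus U^*)/G$ is stably birational to $U/G$, so its function field is not rational. Thus the finite extension in Corollary 0.3(2) is needed.
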